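\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{url}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\geqv}{\geq_{\mathrm{v}}}

\title{Aspherical manifolds dominated by products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed aspherical manifold admits a map of non-zero degree from a non-trivial product if and only if its fundamental group is virtually a direct product of two infinite groups. The splitting can be chosen to match the number and the dimensions of the dominating factors. In particular, an aspherical manifold is dominated by a product of surfaces only if it is virtually homotopy equivalent to one. This answers Gromov's question about products of surfaces for the fundamental classes of all aspherical manifolds. Up to a finite central subgroup, the splitting into two infinite groups holds for every rationally essential manifold dominated by a product.
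\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

A closed oriented manifold $M$ \emph{dominates} a manifold $N$ of the same dimension, written $M\geq N$, if there is a map $M\longrightarrow N$ of non-zero degree. Gromov~\cite[Chapter~5G$_+$]{Gromov} asked which homology classes can be represented by products of surfaces, and predicted that the fundamental classes of irreducible locally symmetric spaces cannot. This led Kotschick and L\"oh to the general problem of deciding which manifolds are dominated by products; see~\cite{Harpe} for a survey.

They call a group \emph{presentable by a product} if two commuting infinite subgroups generate a subgroup of finite index. If the two subgroups can be chosen with trivial intersection, the group is \emph{reducible}. A manifold $N$ is \emph{rationally essential} if its fundamental class has non-zero image in $H_*(\pi_1(N);\Q)$, as happens whenever $N$ is aspherical. Gromov's prediction is confirmed by the following result.

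\begin{thm}[{\cite[Theorems~1.4 and~4.1]{KL}}]\label{t:KL}
If a rationally essential manifold $N$ is dominated by a product, then $\pi_1(N)$ is presentable by a product. If in addition $N$ is non-positively curved, then it is finitely covered by a product.
\end{thm}

Many groups are shown in~\cite{KL,KL2,HK} not to be presentable by products. However, every group with infinite centre is presentable by a product, and so this obstruction cannot characterise the aspherical manifolds dominated by products. Neofytidis~\cite[Theorem~A]{Neo} observed that, for aspherical manifolds, reducibility of the fundamental group is a sufficient condition, and asked how close it comes to being necessary. Outside non-positive curvature, necessity was known in special cases, among them three-manifolds~\cite{KN}, geometric four-manifolds, certain circle bundles, and the five-dimensional Heisenberg manifold~\cite{Neo}. We prove it in general.

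\begin{thm}\label{t:main}
A closed oriented aspherical manifold $N$ is dominated by a product if and only if $\pi_1(N)$ is reducible.

More precisely, if $\dim N=n_1+\dots+n_r$ with all $n_i\geq 1$, then the following are equivalent:
\begin{enumerate}
\item there are closed oriented manifolds $X_i$ of dimensions $n_i$ such that $X_1\times\dots\times X_r\geq N$,
\item a finite covering of $N$ is homotopy equivalent to a product $N_1\times\dots\times N_r$ of aspherical Poincar\'e complexes of dimensions $n_i$.
\end{enumerate}
Given the $X_i$ in~{\rm (1)}, one can choose the $N_i$ in~{\rm (2)} so that each $N_i$ is dominated by a finite covering of~$X_i$.
\end{thm}

No assumption is made about residual finiteness, about the centre of $\pi_1(N)$, or about the Farrell--Jones conjecture. The main step does not even use asphericity. To state it, we need one more notion.

\begin{defn}
A group is \emph{almost reducible} if it contains two commuting infinite subgroups that have finite intersection and generate a subgroup of finite index.
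\end{defn}

For torsion-free groups this is the same as being reducible. The following result strengthens the obstruction in Theorem~\ref{t:KL} for all rationally essential manifolds.

\begin{thm}\label{t:essential}
If a rationally essential manifold, or Poincar\'e complex, is dominated by a product, then its fundamental group is almost reducible.
\end{thm}

Gromov's question arose from a functorial semi-norm. For a manifold $N$ of even dimension put
\[
\|N\|_S=\inf\Bigl\{\sum_k |a_k|\cdot|\chi(S_k)| \Bigm| [N]=\sum_k a_k\,(f_k)_*[S_k]\Bigr\}\in[0,\infty]\ ,
\]
where the sums are finite, the $a_k$ are real numbers, and the $f_k\colon S_k\longrightarrow N$ are maps from products of closed oriented surfaces of genus at least~$2$; compare~\cite{Gromov,CL}. We compute this invariant for all aspherical manifolds.

\begin{thm}\label{t:surfaces}
A closed oriented aspherical manifold $N$ of dimension $2r\geq 2$ is dominated by a product of surfaces if and only if a finite covering of $N$ is homotopy equivalent to a product of surfaces. For $2r\neq 4$ the covering is then homeomorphic to that product. If $N$ has such a covering, then $\|N\|_S=|\chi(N)|$, and otherwise $\|N\|_S=\infty$.
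\end{thm}

Section~\ref{s:prelim} collects some preliminaries. The first part of the paper, Sections~\ref{s:H2} and~\ref{s:central}, contains the proof of Theorem~\ref{t:essential}. There are two ways in which a presentation by a product can fail to give a splitting. The factors may overlap in an infinite central subgroup that cannot be divided between them, or one factor may be absorbed by the centre of the other. We exclude the first possibility using homology in degree two, and the second one using Poincar\'e duality in codimension one.

The second part is devoted to the consequences. In Section~\ref{s:aspherical} we prove Theorem~\ref{t:main} and a cancellation theorem for the domination relation, and in Section~\ref{s:surfaces} we prove Theorem~\ref{t:surfaces}. In Section~\ref{s:examples} we apply our results to groups with infinite centre. Section~\ref{s:final} concerns splittings up to homeomorphism and projective varieties. The Appendix compares the different group-theoretic conditions.

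\section{Preliminaries}\label{s:prelim}

All manifolds are closed, connected and oriented, and all factors of a product have positive dimension. Homology and cohomology have rational coefficients unless stated otherwise. For an Abelian group $A$ we write $A_\Q=A\otimes\Q$.

\subsection{Poincar\'e complexes}

By a \emph{Poincar\'e complex} we mean a connected, finitely dominated, oriented Poincar\'e complex in the sense of Wall~\cite{Wall}. Every manifold has the homotopy type of one. Degrees, domination and rational essentialness are defined as for manifolds. We use the following standard facts.

\begin{itemize}
\item[(P1)] The fundamental group of a Poincar\'e complex is finitely presented, and it is torsion-free if the complex is aspherical. Finite coverings of (rationally essential) Poincar\'e complexes are (rationally essential) Poincar\'e complexes.
\item[(P2)] A map of non-zero degree between Poincar\'e complexes is surjective in rational homology, and the image of the fundamental group has finite index.
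\item[(P3)] A product of two connected complexes is a Poincar\'e complex if and only if both factors are, and then the dimensions add; see~\cite{Wall,Gottlieb}.
\end{itemize}

We also use Thom's theorem~\cite{Thom} that the rational homology of any space is spanned by the images of fundamental classes of manifolds. In particular, every Poincar\'e complex is dominated by a manifold.

\subsection{Commuting subgroups}

The next lemma is~\cite[Lemma~3.3]{KL}, supplemented by a finiteness statement. It allows us to avoid the full centre of the group.

\begin{lem}\label{l:fg}
Let $\Gamma$ be a finitely presented group generated by two commuting finitely generated subgroups $\Gamma_1$ and $\Gamma_2$. Then $A=\Gamma_1\cap\Gamma_2$ is a finitely generated central subgroup of $\Gamma$, and there is a central extension
\begin{equation}\label{eq:ext}
1\longrightarrow A\longrightarrow\Gamma_1\times\Gamma_2\stackrel{\varphi}{\longrightarrow}\Gamma\longrightarrow 1\ ,
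\end{equation}
in which $a\in A$ is sent to $(a,a^{-1})$ and $\varphi$ is the multiplication.
\end{lem}

\begin{proof}
The group $A$ commutes with both $\Gamma_i$ and is therefore central. Exactness of~\eqref{eq:ext} is clear. The kernel of an epimorphism from a finitely generated group to a finitely presented one is the normal closure of a finite set. Since this kernel is central, it is finitely generated.
\end{proof}

\subsection{Pontryagin products}\label{ss:pontryagin}

Let $A$ be a finitely generated, torsion-free, central subgroup of a group $\Gamma$. The multiplication $m\colon A\times\Gamma\longrightarrow\Gamma$ is a homomorphism, and the formula $\alpha\cdot\beta=m_*(\alpha\times\beta)$ turns $H_*(\Gamma)$ into a graded module over the Pontryagin algebra $H_*(A)=\Lambda^*A_\Q$.

On $H_l(A)=\Lambda^lA_\Q$, the cap product with $\xi\in H^1(A)$ is the contraction with $\xi$, up to a sign depending only on $l$. Thus, if $v_1,\dots,v_k$ is a basis of $A_\Q$ and $\xi_1,\dots,\xi_k$ is the dual basis, then Euler's identity in the exterior algebra reads
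\begin{equation}\label{eq:euler}
\sum_{j=1}^k v_j\cdot(\xi_j\cap\alpha)=\pm\, l\,\alpha\qquad\text{for all }\alpha\in H_l(A)\ .
\end{equation}

If $u\in H^1(\Gamma)$ vanishes on $A$, then $m^*u=1\times u$. By naturality of the cap product it follows that
\begin{equation}\label{eq:cap}
u\cap(\alpha\cdot\beta)=\pm\,\alpha\cdot(u\cap\beta)
\end{equation}
for all homogeneous classes $\alpha\in H_*(A)$ and $\beta\in H_*(\Gamma)$.

\section{Central products and the second homology}\label{s:H2}

A presentation by a product that comes from a map of non-zero degree has a homological property that general presentations do not have.

\begin{lem}\label{l:H2}
Let $N$ be a Poincar\'e complex with fundamental group $\Gamma$, and let $f\colon X_1\times X_2\longrightarrow N$ be a $\pi_1$-surjective map of non-zero degree. Denote by $\Gamma_i\subset\Gamma$ the image of $\pi_1(X_i)$. Then the multiplication induces a surjection $H_2(\Gamma_1\times\Gamma_2)\longrightarrow H_2(\Gamma)$.
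\end{lem}

\begin{proof}
In the composition
\[
H_2(X_1\times X_2)\longrightarrow H_2(N)\longrightarrow H_2(\Gamma)
\]
the first map is surjective by (P2), and the second one by Hopf's theorem. The composition factors through $H_2(\Gamma_1\times\Gamma_2)$, because a map to $B\Gamma$ is determined up to homotopy by its effect on fundamental groups.
\end{proof}

We now show that this property allows one to divide the intersection $\Gamma_1\cap\Gamma_2$ between the two factors.

\begin{prop}\label{p:split}
In the situation of Lemma~\ref{l:fg}, assume that
\begin{enumerate}
\item the map $\varphi_*\colon H_2(\Gamma_1\times\Gamma_2)\longrightarrow H_2(\Gamma)$ is surjective, and
\item the map $A_\Q\longrightarrow H_1(\Gamma)$ is zero.
\end{enumerate}
Then there are subgroups $G_i\subset\Gamma_i$ such that $G_iA$ has finite index in $\Gamma_i$, the intersection $G_1\cap G_2$ is finite, and $G_1G_2$ has finite index in $\Gamma$.
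\end{prop}

\begin{proof}
Let $j_i\colon A_\Q\longrightarrow H_1(\Gamma_i)$ be induced by the inclusion, and let $V_i$ be its kernel. We first prove that
\begin{equation}\label{eq:sum}
A_\Q=V_1\oplus V_2\ .
\end{equation}
The five-term exact sequence~\cite{Stallings} of the central extension~\eqref{eq:ext} is
\[
H_2(\Gamma_1\times\Gamma_2)\stackrel{\varphi_*}{\longrightarrow}H_2(\Gamma)\longrightarrow A_\Q
\xrightarrow{(j_1,-j_2)}H_1(\Gamma_1)\oplus H_1(\Gamma_2)\longrightarrow H_1(\Gamma)\ .
\]
By assumption~(1) the map $(j_1,-j_2)$ is injective, which means that $V_1\cap V_2=0$. Now let $a\in A_\Q$. By assumption~(2) the pair $(j_1(a),0)$ maps to zero in $H_1(\Gamma)$, so it equals $(j_1(b),-j_2(b))$ for some $b\in A_\Q$. Then $a-b\in V_1$ and $b\in V_2$. This proves~\eqref{eq:sum}.

Next we construct the subgroups. Choose a linear projection of $H_1(\Gamma_i)$ onto the subspace $j_i(A_\Q)$, and let $G_i$ be the kernel of the resulting homomorphism
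\[
\rho_i\colon\Gamma_i\longrightarrow H_1(\Gamma_i)\longrightarrow j_i(A_\Q)\ .
\]
The groups $\rho_i(A)\subset\rho_i(\Gamma_i)$ are finitely generated and span the same rational vector space. Hence $G_iA=\rho_i^{-1}(\rho_i(A))$ has finite index in $\Gamma_i$.

The group $A_i=G_i\cap A$ is the preimage of $V_i$ under $A\longrightarrow A_\Q$. As $A$ is finitely generated, \eqref{eq:sum} shows that $A_1\cap A_2$ is finite and that $A_1A_2$ has finite index in $A$. Since $G_1\cap G_2\subset A$, the first statement says that $G_1\cap G_2$ is finite. The second one implies that $G_1G_2$ has finite index in $G_1G_2A=(G_1A)(G_2A)$, which in turn has finite index in~$\Gamma$.
\end{proof}

\begin{ex}\label{ex:H5}
The five-dimensional integral Heisenberg group is generated by two commuting copies of the three-dimensional one, meeting in their common centre. Here $V_1=V_2=A_\Q\neq 0$. Therefore assumption~(1) fails, and this presentation is not induced by a map of non-zero degree.
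\end{ex}

\begin{ex}\label{ex:absorbed}
Let $\Gamma_2=\Gamma$ be any Heisenberg group, and let $\Gamma_1$ be its centre. Then $\varphi$ has a section, both assumptions of Proposition~\ref{p:split} hold, and $G_1$ is trivial. Thus a different argument is needed to ensure that the $G_i$ are infinite.
\end{ex}

\section{Central factors and duality in codimension one}\label{s:central}

In this section we rule out the situation of Example~\ref{ex:absorbed}, and then prove Theorem~\ref{t:essential}.

\begin{prop}\label{p:central}
Let $N$ be a rationally essential Poincar\'e complex with fundamental group $\Gamma$, and let $f\colon X_1\times X_2\longrightarrow N$ be a map of non-zero degree. Suppose that the image $A$ of $\pi_1(X_1)$ is torsion-free and central in $\Gamma$. Then the map $A_\Q\longrightarrow H_1(\Gamma)$ is non-zero.
\end{prop}

\begin{proof}
Let $n=\dim N$, $l=\dim X_1\geq 1$ and $d=\deg f$. Let $c\colon N\longrightarrow B\Gamma$ be the classifying map, and put $\gamma=c_*[N]\neq 0$. The restrictions of $f$ to the factors determine maps $g\colon X_1\longrightarrow BA$ and $h\colon X_2\longrightarrow B\Gamma$. Comparing the effects on fundamental groups, we see that $c\circ f$ is homotopic to $Bm\circ(g\times h)$. With $\beta=h_*[X_2]$ this gives
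\begin{equation}\label{eq:factor}
c_*f_*(x\times[X_2])=g_*(x)\cdot\beta\qquad\text{for all }x\in H_*(X_1)\ .
\end{equation}
In particular $d\gamma=\alpha\cdot\beta$, where $\alpha=g_*[X_1]\in H_l(A)$.

Choose dual bases $v_j$ and $\xi_j$ as in Subsection~\ref{ss:pontryagin}, and put
\[
x_j=g^*\xi_j\cap[X_1]\in H_{l-1}(X_1)\ .
\]
The class $f_*(x_j\times[X_2])\in H_{n-1}(N)$ is Poincar\'e dual to a class in $H^1(N)$. Every such class comes from the fundamental group, so there is a $u_j\in H^1(\Gamma)$ with
\[
f_*(x_j\times[X_2])=c^*u_j\cap[N]\ .
\]
We apply $c_*$ to this equation. By~\eqref{eq:factor} and naturality of the cap product the result is
\[
(\xi_j\cap\alpha)\cdot\beta=u_j\cap\gamma\ .
\]
Multiplying by $v_j$, summing over $j$, and using~\eqref{eq:euler}, we obtain
\begin{equation}\label{eq:self}
\pm\, l\,d\,\gamma=\sum_{j=1}^k v_j\cdot(u_j\cap\gamma)\ .
\end{equation}

Suppose now that $A_\Q\longrightarrow H_1(\Gamma)$ is zero. For $p\geq 0$ let $F^p\subset H_*(\Gamma)$ be the span of all products $\lambda\cdot y$ with $\lambda\in\Lambda^pA_\Q$ and $y\in H_*(\Gamma)$. Every $u_j$ vanishes on $A$, so the cap product with $u_j$ preserves $F^p$ by~\eqref{eq:cap}. Multiplication by $v_j$ maps $F^p$ to $F^{p+1}$. As $ld\neq 0$, equation~\eqref{eq:self} shows that $\gamma\in F^p$ implies $\gamma\in F^{p+1}$. But $F^0=H_*(\Gamma)$ and $F^{k+1}=0$. Hence $\gamma=0$, contradicting the essentialness of $N$.
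\end{proof}

\begin{rem}
It is a classical principle that a central element which survives in $H_1(\Gamma)$ splits off a virtual direct factor. It underlies the work of Conner and Raymond~\cite{CR} on torus actions, and that of K\c{e}dra, Kotschick and Morita~\cite{KKM} on loops of diffeomorphisms with non-zero volume flux. The latter give maps $S^1\times N\longrightarrow N$, and Poincar\'e duality shows that their orbits are homologically non-trivial. Proposition~\ref{p:central} reaches a similar conclusion without any action on~$N$.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{t:essential}]
Let $f\colon X_1\times X_2\longrightarrow N$ have non-zero degree. A group is almost reducible as soon as one of its subgroups of finite index is. By (P1) and (P2) we may therefore replace $N$ by a finite covering and assume that $f$ is $\pi_1$-surjective. Let $\Gamma=\pi_1(N)$, let $\Gamma_i$ be the image of $\pi_1(X_i)$, and let $A=\Gamma_1\cap\Gamma_2$. Lemma~\ref{l:fg} applies, and we distinguish two cases.

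\begin{enumerate}
\item \emph{The map $A_\Q\longrightarrow H_1(\Gamma)$ is non-zero.} Then there are an element $a\in A$ and a homomorphism $\psi\colon\Gamma\longrightarrow\Z$ with $\psi(a)\neq 0$. Since $a$ is central, $\langle a\rangle\times\ker\psi$ is a subgroup of finite index in $\Gamma$. If $\ker\psi$ were finite, then $\Gamma$ would be virtually cyclic and would have no rational homology in degrees $\geq 2$. This is impossible, because $N$ is rationally essential of dimension at least~$2$. Thus $\Gamma$ is reducible.

\item \emph{The map $A_\Q\longrightarrow H_1(\Gamma)$ is zero.} By Lemma~\ref{l:H2} we can apply Proposition~\ref{p:split}, and it remains to prove that both $G_i$ are infinite. Suppose that one of them, say $G_1$, is finite. Then $A$ has finite index in $\Gamma_1$. Choose a torsion-free subgroup $A'\subset A$ of finite index, and let $X_1'$ be the finite covering of $X_1$ corresponding to the preimage of $A'$. The composition $X_1'\times X_2\longrightarrow N$ has non-zero degree, and it maps $\pi_1(X_1')$ onto the central subgroup $A'$. By Proposition~\ref{p:central} the map $A'_\Q\longrightarrow H_1(\Gamma)$ is non-zero, which is a contradiction.
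\end{enumerate}
In both cases $\Gamma$ is almost reducible.
\end{proof}

\begin{rem}
Essentialness cannot be dropped, since $M\times S^2$ has the same fundamental group as $M$. The converse of Theorem~\ref{t:essential} is false for manifolds that are not aspherical: there are rationally essential manifolds with reducible fundamental groups that are not dominated by products~\cite{KL}.
\end{rem}

\section{Aspherical manifolds}\label{s:aspherical}

\subsection{Irreducible factors}

We call an aspherical Poincar\'e complex of positive dimension \emph{irreducible} if its fundamental group is not reducible. Since this group is torsion-free, Theorem~\ref{t:essential} shows that an irreducible complex is not dominated by a product.

\begin{lem}\label{l:factors}
Every aspherical manifold $N$ of positive dimension has a finite covering homotopy equivalent to $Y_1\times\dots\times Y_s$, where $s\geq 1$ and the $Y_j$ are irreducible aspherical Poincar\'e complexes.
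\end{lem}

\begin{proof}
Suppose that a subgroup of finite index in $\pi_1(N)$ is a direct product of $s$ infinite groups. By (P3) their classifying spaces are Poincar\'e complexes of positive dimensions, so that $s\leq\dim N$. When $s$ is maximal, all the factors are irreducible.
\end{proof}

We refer to the $Y_j$ as \emph{irreducible factors} of $N$. The first step in the proof of the next proposition is the argument of Kotschick, L\"oh and Neofytidis~\cite[Lemma~3.1]{KLN}.

\begin{prop}\label{p:partition}
Let $X_1,\dots,X_r$ be Poincar\'e complexes of positive dimensions, let $Y_1,\dots,Y_s$ be irreducible aspherical Poincar\'e complexes, and let
\[
f\colon X_1\times\dots\times X_r\longrightarrow Y_1\times\dots\times Y_s
\]
be a map of non-zero degree. Then there is a partition $\{1,\dots,s\}=J_1\sqcup\dots\sqcup J_r$ into non-empty sets such that $X_i\geq\prod_{j\in J_i}Y_j$ for every $i$.
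\end{prop}

\begin{proof}
Let $f_j$ be the $j$-th component of $f$, let $f_{ij}\colon X_i\longrightarrow Y_j$ be its restriction to the $i$-th factor, and let $\omega_j$ be the cohomological fundamental class of $Y_j$.

Let $a\in H_*(X_i)$ and $b\in H_*(\prod_{i'\neq i}X_{i'})$ be classes of positive degrees adding up to $\dim Y_j$. We claim that $f_j^*\omega_j$ vanishes on $a\times b$. By Thom's theorem we may assume that $a$ and $b$ are represented by manifolds. The value in question is then the degree of a map from a product to $Y_j$, and this degree is zero. By the K\"unneth formula, the claim means that
\begin{equation}\label{eq:primitive}
f_j^*\omega_j=\sum_{i=1}^r \operatorname{pr}_i^*f_{ij}^*\omega_j\ .
\end{equation}

The product of the classes $f_j^*\omega_j$ is non-zero. When we expand it using~\eqref{eq:primitive}, the terms are indexed by the maps $\{1,\dots,s\}\longrightarrow\{1,\dots,r\}$. Choose a non-zero term, and let the $J_i$ be the fibres of the corresponding map. Then each class $\prod_{j\in J_i}f_{ij}^*\omega_j\in H^*(X_i)$ is non-zero. The degrees of these $r$ classes add up to $\sum_i\dim X_i$, so the $i$-th one has degree exactly $\dim X_i$. Hence $J_i$ is not empty, and the map $(f_{ij})_{j\in J_i}$ has non-zero degree.
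\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $X_1\times\dots\times X_r\longrightarrow N$ have non-zero degree, and let $N'\simeq Y_1\times\dots\times Y_s$ be as in Lemma~\ref{l:factors}. A subgroup of finite index in a direct product contains a product of subgroups of finite index in the factors. So there are finite coverings $X_i'$ of the $X_i$ for which the given map lifts to $X_1'\times\dots\times X_r'\longrightarrow N'$. The lift has non-zero degree. We apply Proposition~\ref{p:partition} to it, and put $N_i=\prod_{j\in J_i}Y_j$. This proves that (1) implies (2), as well as the last sentence of the theorem.

Conversely, if (2) holds, then by Thom's theorem each $N_i$ is dominated by a manifold, and the product of these manifolds dominates $N$; compare~\cite[Theorem~A]{Neo}. Finally, by (P3), the group $\pi_1(N)$ is reducible if and only if (2) holds with $r=2$ for some $n_1$ and $n_2$.
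\end{proof}

\begin{cor}
For an aspherical manifold $N$, the partition of $\dim N$ into the dimensions of irreducible factors does not depend on the choice of these factors. If $M$ is aspherical and $M\geq N$, then the partition of $N$ refines that of~$M$.
\end{cor}

\begin{proof}
Choose irreducible factors of $M$ and of $N$. Then $M$, and hence $N$, is dominated by $X_1\times\dots\times X_r$, where the $X_i$ have the dimensions of the factors of $M$. The proof above shows that the second partition refines the first. For $M=N$ it follows that any two choices give partitions refining each other.
\end{proof}

\subsection{Cancellation}

Kotschick, L\"oh and Neofytidis~\cite[Theorem~2.2]{KLN} proved that $M\times W\geq N\times W$ implies $M\geq N$, provided that $N$ is not dominated by a product. They left open how far this proviso is needed. For aspherical $N$ and $W$ it can be removed at the price of a finite covering.

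Write $X\geqv Y$ if a finite covering of $X$ dominates $Y$. This relation is compatible with products, and by pulling back coverings one sees that it is transitive.

\begin{thm}
Let $M$, $N$ and $W$ be manifolds of positive dimensions, with $N$ and $W$ aspherical. If $M\times W\geqv N\times W$, then $M\geqv N$.
\end{thm}

\begin{proof}
Let $(Y_j)_{j\in J}$ and $(Y_k)_{k\in K}$ be irreducible factors of $N$ and of $W$, and put $Y_0=M$. A product of finite coverings of the $Y_i$, $i\in\{0\}\sqcup K$, dominates the product of the $Y_l$, $l\in J\sqcup K$. Proposition~\ref{p:partition} gives a surjection $p\colon J\sqcup K\longrightarrow\{0\}\sqcup K$ such that
\begin{equation}\label{eq:children}
Y_i\geqv\prod_{p(l)=i}Y_l\qquad\text{for all }i\in\{0\}\sqcup K\ .
\end{equation}
Thus $\dim Y_l\leq\dim Y_{p(l)}$, with equality only if $l$ is the unique preimage of $p(l)$. Equality holds along each periodic orbit of $p$, and so no element outside such an orbit is mapped into it. The elements of $J$ are not periodic, and therefore reach $0$ under iteration of $p$.

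The indices that reach $0$ form a finite tree with root $0$. As $p$ is surjective, the set of its leaves is exactly $J$. Applying~\eqref{eq:children} successively along this tree, we find that $M\geqv\prod_{j\in J}Y_j\geq N$.
\end{proof}

\section{Products of surfaces}\label{s:surfaces}

\begin{proof}[Proof of Theorem~\ref{t:surfaces}]
By the work of Eckmann, M\"uller and Linnell~\cite{EM,EL}, every two-dimensional aspherical Poincar\'e complex is homotopy equivalent to a surface. So the first assertion follows from Theorem~\ref{t:main} with all $n_i=2$.

A product of aspherical surfaces is non-positively curved. Farrell and Jones~\cite{FJ} proved that, in dimensions $\geq 5$, a manifold homotopy equivalent to a non-positively curved one is homeomorphic to it. Together with the classification of surfaces this gives the second assertion.

If $\|N\|_S$ is finite, then one of the maps $f_k$ in its definition has non-zero degree. It therefore remains to compute $\|N\|_S$ when $N$ has a covering $N'$, with $q$ sheets say, homotopy equivalent to a product $\Sigma_1\times\dots\times\Sigma_r$ of aspherical surfaces. If one of the $\Sigma_j$ is a torus, then $\chi(N)=0$. Also $\|N\|_S=0$, because a surface of genus~$2$ maps to the torus with arbitrarily large degree.

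Assume now that all $\Sigma_j$ have genus at least $2$, so that they are irreducible. The covering shows that $\|N\|_S\leq|\chi(N')|/q=|\chi(N)|$. For the opposite inequality it suffices to prove
\begin{equation}\label{eq:kneser}
|\chi(S)|\geq|\deg f|\cdot|\chi(N)|
\end{equation}
for every map $f\colon S\longrightarrow N$ from a product $S=S_1\times\dots\times S_r$ of surfaces of genus at least~$2$. We may assume that $\deg f\neq 0$. Lifting $f$ to a map from a product of finite coverings of the $S_i$ to $N'$ multiplies both sides of~\eqref{eq:kneser} by the same number. So we may also assume that $N=\Sigma_1\times\dots\times\Sigma_r$.

Let $d_{ij}$ be the degree of $f_{ij}\colon S_i\longrightarrow\Sigma_j$. Squaring~\eqref{eq:primitive} and using $\omega_j^2=0$, we get $d_{ij}d_{i'j}=0$ for $i\neq i'$. Hence there is a permutation $\sigma$ with $\deg f=\prod_j d_{\sigma(j)j}$. Kneser's inequality~\cite{Kneser} says that $|\chi(S_{\sigma(j)})|\geq|d_{\sigma(j)j}|\cdot|\chi(\Sigma_j)|$, and taking the product over $j$ gives~\eqref{eq:kneser}.
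\end{proof}

\section{Groups with infinite centre}\label{s:examples}

All the groups in this section are presentable by products, so that the obstruction in Theorem~\ref{t:KL} does not apply to them.

\subsection{Nilpotent groups}

By Malcev's correspondence, a finitely generated torsion-free nilpotent group is reducible if and only if its rational Lie algebra is a direct sum of two non-zero ideals. Such a decomposition also splits a finite covering of the associated nilmanifold. Thus Theorem~\ref{t:main} gives:

\begin{cor}
A nilmanifold is dominated by a product if and only if its rational Lie algebra is decomposable, and it is then finitely covered by a product of nilmanifolds.
\end{cor}

\begin{ex}
A nilpotent Lie algebra with one-dimensional centre is indecomposable. By Theorem~\ref{t:essential}, a rationally essential manifold whose fundamental group is an integral Heisenberg group is never dominated by a product. For the Heisenberg manifolds of dimensions three and five this was proved in~\cite{KN} and~\cite{Neo} respectively.
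\end{ex}

\subsection{Central extensions}

The following proposition is close to~\cite[Theorem~D]{Neo}.

\begin{prop}\label{p:extension}
Let $1\longrightarrow Z\longrightarrow\Gamma\longrightarrow Q\longrightarrow 1$ be a central extension with $Z\cong\Z$ and with non-zero rational Euler class. If $Q$ is not presentable by a product, then $\Gamma$ is not almost reducible.
\end{prop}

\begin{proof}
Suppose that $G_1$ and $G_2$ are commuting infinite subgroups with finite intersection, and that $G_1G_2$ has finite index. One of them, say $G_2$, has finite image in $Q$, so $G_2\cap Z$ is infinite. It follows that $G_1\cap Z$ is trivial, and $G_1$ maps isomorphically onto a subgroup of finite index in $Q$. The extension splits over this subgroup, and by transfer the rational Euler class vanishes.
\end{proof}

\begin{ex}\label{ex:MCG}
Let $\Gamma$ be the mapping class group of a surface of genus $g\geq 2$ with one boundary component. It is a central extension by $\Z$ of the mapping class group of the closed surface with a marked point, and the latter is not presentable by a product~\cite[Corollary~3.10]{KL}. Over the point-pushing subgroup the extension is that of the unit tangent bundle~\cite{FM}, so its rational Euler class is non-zero. Hence no rationally essential manifold with fundamental group $\Gamma$ is dominated by a product.
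\end{ex}

\subsection{Circle bundles}

Neofytidis~\cite[Theorem~C]{Neo} treated circle bundles over aspherical manifolds whose fundamental groups are not presentable by products. We can now allow the base to be a product.

\begin{cor}\label{c:bundles}
Let $E\longrightarrow B$ be an oriented circle bundle over an aspherical manifold, and assume that all subgroups of finite index in $\pi_1(B)$ have trivial centre. Then $E$ is dominated by a product if and only if $\pi_1(B)$ has a subgroup $Q_1\times Q_2$ of finite index, with $Q_2$ infinite, on which the rational Euler class is pulled back from $Q_1$.
\end{cor}

\begin{proof}
If $E$ is dominated by a product, then $\pi_1(E)$ has a subgroup $G_1\times G_2$ of finite index with both factors infinite. By the assumption on $B$, the centre $Z$ of this subgroup is its intersection with the fundamental group of the fibre. Being infinite cyclic, $Z$ lies in one of the factors, say in $G_1$. The groups $Q_1=G_1/Z$ and $Q_2=G_2$ have the required property.

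Conversely, given $Q_1\times Q_2$, the integral Euler class differs by a torsion class from the pullback of its restriction to $Q_1$. A torsion class in degree two is the Bockstein image of a homomorphism to a finite cyclic group. It therefore vanishes on a product $Q_1'\times Q_2'$ of subgroups of finite index. The preimage of this product in $\pi_1(E)$ has $Q_2'$ as a direct factor, and so $\pi_1(E)$ is reducible.
\end{proof}

\begin{ex}\label{ex:bundle}
Let $B$ be a product of $r\geq 2$ surfaces of genus at least $2$, and let the Euler class $e$ be the sum of the pullbacks of their orientation classes. Then $e^r\neq 0$, whereas $Q_1$ in Corollary~\ref{c:bundles} would have cohomological dimension less than $2r$. So $E$ is not dominated by a product, although $\pi_1(E)$ is generated by two commuting subgroups of infinite index.
\end{ex}

\section{Final remarks}\label{s:final}

\subsection{Splittings up to homeomorphism}

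Theorem~\ref{t:main} is a statement about homotopy types, as is the domination relation itself. We do not claim that the factors $N_i$ are manifolds. That is an instance of Wall's realisation problem for Poincar\'e duality groups, for which a counterexample in dimension four has been announced~\cite{OpenAI}.

Under additional hypotheses one can combine our result with L\"uck's product theorem~\cite{Lueck}. Suppose that $r=2$, that $\dim N\geq 5$, that $n_1,n_2\notin\{3,4,5\}$, and that $\pi_1(N)$ and its subgroups satisfy the Farrell--Jones conjectures in $K$- and $L$-theory. Then the covering in Theorem~\ref{t:main} is homeomorphic to a product of aspherical manifolds of dimensions $n_1$ and~$n_2$.

\subsection{Varieties dominated by products of curves}

There is a parallel problem in algebraic geometry, going back to Grothendieck and Serre and studied by Schoen~\cite{Schoen}: which varieties admit dominant rational maps from products of curves? For aspherical varieties the answer follows from the topological one.

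\begin{cor}
A smooth complex projective variety $V$ with contractible universal covering admits a dominant rational map from a product of curves if and only if a finite \'etale covering of $V$ is isomorphic to a product of curves and an Abelian variety.
\end{cor}

\begin{proof}
The condition is sufficient because Abelian varieties are quotients of Jacobians. For the converse, note that $V$ contains no rational curves, since $\pi_2(V)=0$. So a dominant rational map from a product of smooth projective curves to $V$ is a morphism. Fixing suitable coordinates, we can make it generically finite. By Theorem~\ref{t:surfaces}, a finite \'etale covering $V'$ of $V$ is homotopy equivalent to $\Sigma_1\times\dots\times\Sigma_s\times T^{2k}$, with all $\Sigma_j$ of genus at least~$2$.

The projection $\pi_1(V')\longrightarrow\pi_1(\Sigma_j)$ has finitely generated kernel, and is therefore induced by a holomorphic map to a curve $C_j$ homeomorphic to $\Sigma_j$; see~\cite{Catanese}. Poincar\'e's reducibility theorem, applied to the Albanese variety of $V'$, supplements these maps to a morphism
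\[
F\colon V'\longrightarrow C_1\times\dots\times C_s\times T
\]
that induces an isomorphism on $H_1$, where $T$ is an Abelian variety of dimension $k$. On fundamental groups, $F$ maps the factor $\Z^{2k}$ injectively to $\pi_1(T)$. Thus $\pi_1(F)$ is injective with image of finite index, and $F$ lifts to a homotopy equivalence onto a finite covering of the target. The lift has degree one, and it contracts no curve because it is injective in homology. Hence it is an isomorphism. So $F$ is \'etale, and a further covering of $V'$ is a product of the required kind.
\end{proof}

\section*{Appendix: Comparison of the conditions}

Table~\ref{table} compares three properties of a group. The first is the obstruction of Kotschick and L\"oh~\cite{KL,KL2}. The second, used by Neofytidis~\cite{Neo} for circle bundles, says that there is no presentation by a product of two subgroups of infinite index (``not IIPP''). The third is the obstruction in Theorem~\ref{t:essential}. By Theorem~\ref{t:main}, it is the only obstruction to domination by products for aspherical manifolds.

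\begin{table}[h]
\footnotesize
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|ccc}
 & not presentable & not & not almost\\[-3pt]
group & by a product & IIPP & reducible\\ \hline
non-elementary hyperbolic & $\checkmark$ & $\checkmark$ & $\checkmark$\\
Heisenberg, dimension $3$ & --- & $\checkmark$ & $\checkmark$\\
mapping class group in Example~\ref{ex:MCG} & --- & $\checkmark$ & $\checkmark$\\
Heisenberg, dimension $\geq 5$ & --- & --- & $\checkmark$\\
$\pi_1(E)$ in Example~\ref{ex:bundle} & --- & --- & $\checkmark$
\end{tabular}
\medskip
\caption{Comparison of the conditions}\label{table}
\end{table}

\end{document}
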